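# An Almost-Optimal Fully Dynamic Algorithm for Exact Minimum Cut in Weighted Planar Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

The dynamic minimum cut problem for planar graphs asks for the exact weight of a global minimum cut in a weighted, undirected planar graph after every edge insertion, deletion or change of weight.

The fastest algorithm known to us [ESA'11] spends $\tilde O(n^{5/6})$ time per update. For the related problems of dynamic distances and $s$-$t$ cuts, polynomial time per operation is conditionally unavoidable [FOCS'16].

We give a deterministic online algorithm with amortized update time $2^{O(\sqrt{\log n})}=n^{o(1)}$ for arbitrary nonnegative real weights. The same bound holds for the weight of a shortest cycle.

The algorithm shares the aim of Das, Probst Gutenberg and Wulff-Nilsen [SODA'22] of storing a dense distance graph (DDG) in a form that changes little from one update to the next. We show that the DDG entries not exceeding the girth have an exact encoding of linear size, and that this encoding undergoes only a linear number of changes in total under edge deletions.

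## 1 Introduction

The dynamic minimum cut problem for planar graphs is the following. An undirected plane graph $G=(V,E,w)$ with nonnegative weights is modified by a sequence of updates. An update changes the weight of an edge, deletes an edge, or inserts an edge at a given position that keeps the embedding planar. After each update we must report the least total weight of the edges leaving a nonempty proper subset of $V$. By planar duality, this amounts to maintaining the *girth*, the weight of a shortest cycle.

Łącki and Sankowski [ŁS11] solve the static problem in $O(n\log\log n)$ time and the dynamic problem in $\tilde O(n^{5/6})$ time per update, where $\tilde O$ hides polylogarithmic factors. We know of no later improvement. Subpolynomial update time has been achieved only when the answer may be approximate or the minimum cut is a small integer.

Other dynamic planar problems are hard precisely when the weights are large and the answers must be exact. Under the APSP conjecture, distances cannot be maintained with update and query time $O(n^{1/2-\epsilon})$, and neither can the girth of a planar *digraph* [AD16].

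**Research Question 1.** *Does exact minimum cut in weighted planar graphs require polynomial update time?*

Exact dynamic algorithms for planar graphs usually rest on two notions.

**Definition 1.1 ($r$-division).** An *$r$-division* of a graph with $N$ edges is a partition of its edges into *pieces* of at most $r$ edges each, with $O(N/\sqrt r)$ boundary vertices in total. A *boundary vertex* is one that lies in more than one piece.

**Definition 1.2 (DDG).** The *dense distance graph* of a graph $P$ with terminal set $K$ is the complete graph on $K$ weighted by the distances in $P$.

One keeps the DDG of each piece, with its boundary vertices as terminals, and recomputes it whenever the piece is updated [FR06, INSW11, ŁS11]. A piece typically has $\sqrt r$ boundary vertices, and a single update may change almost all of its $r$ entries.

Das, Probst Gutenberg and Wulff-Nilsen [DPW22] showed how to avoid this recomputation. When a weight decreases, the targets that benefit a given source form an interval of each boundary face. The DDG can therefore be kept in an encoding that needs only $\tilde O(\sqrt r)$ changes. Weight increases are handled by looking ahead. For a window of time, one gives each edge the largest weight it takes in the window, and every version in the window then arises from this graph by decreases.

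Two obstacles prevent a direct application to Research Question 1. Looking ahead is impossible online. Moreover, keeping only the boundary vertices shrinks the graph by a factor of $\sqrt r$, so a recursion gains nothing if it also multiplies the number of updates by $\sqrt r$.

**Research Question 2.** *Can the part of a DDG that matters for shortest cycles be maintained online, with a constant amortized number of changes?*

## 2 Contributions

We answer the first question in the negative. The following bound is optimal up to a factor $n^{o(1)}$.

**Theorem 2.1 (Dynamic Minimum Cut).** *Let $G$ be an undirected plane graph with nonnegative real weights, $n$ vertices, and $O(n)$ edges at all times. A deterministic data structure processes any online sequence of $t$ updates in total time $(n+t)\cdot 2^{O(\sqrt{\log n})}$, including preprocessing. After each update it returns the exact weight of a minimum cut and the exact girth in $O(1)$ time. It can list the edges of a minimum cut in $O(\sqrt{\log n})$ time per edge.*

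**Remark.** Weights are only added and compared, so the running time does not depend on their magnitude. The bound is amortized. We do not obtain a worst-case or a polylogarithmic bound.

The theorem follows from a positive answer to the second question. Write $g(P)$ for the girth of $P$. Call a graph *subcubic* if it has no loops and its maximum degree is at most three. Call weights *generic* if they are positive and distinct edge sets have distinct weights. Both conditions are easy to arrange.

**Theorem 2.2 (Short DDG Entries).** *Let $P$ be a subcubic planar graph with at most $r$ edges, generic weights, and a terminal set $K$. Consider an online sequence of operations. Each one either adds a terminal, or deletes an edge and makes both of its ends terminals.*

*With $r^{O(1)}$ time for initialization and for each operation, one can deterministically maintain a shortest cycle of $P$ and a graph $\mathrm{Sk}(P,K)$ with the following properties.*

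1. *It is obtained from a subgraph of $P$ by suppressing non-terminal vertices of degree two.*
2. *It contains every shortest path between two terminals whose weight is at most $g(P)$.*
3. *If there are $k$ terminals at the end, then $O(k)$ edges are ever inserted into it or deleted from it, counting its initial edges.*

Section 5 proves Theorem 2.2. Appendices A and B derive Theorem 2.1 from it.

**Conceptual Contribution.** The first idea below follows the viewpoint of [DPW22]; the other two resemble steps in their approach.

- *The DDG is stored in an encoding that changes slowly.* A shortest cycle never uses an entry larger than the girth. Once these entries are dropped, a planar encoding of linear size exists. Without this restriction, distance-preserving minors of planar graphs can require $\Omega(k^2)$ vertices [KNZ14].
- *Deletions are handled through the graph in which all deletions of a window have already happened.* We need this graph only in the analysis. Apart from the deleted edges, every earlier encoding is contained in its encoding, so the algorithm can discover that encoding gradually and online.
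- *Planarity forces contiguous intervals.* An argument of this kind, applied to the non-tree edges of a spanning tree, gives the linear size bound (Lemma 5.5).

## 3 Related Work

**Dynamic Cuts and Cycles in Planar Graphs.** The closest earlier result is [ŁS11]. Karczmarz [Kar21] maintains $(1+\epsilon)$-approximate shortest cycles and cuts in planar digraphs in sublinear time.

Exact $s$-$t$ cuts can be maintained in $\tilde O(n^{2/3})$ time [INSW11], and in $\tilde O(\sqrt n)$ time offline [DPW22]. The lower bound of [AD16] carries over to them by duality. Filtser et al. maintain $(1+\epsilon)$-approximate distances in subpolynomial time [FGPP24], and the recent paper [FGM+26] studies all-pairs cuts in fully dynamic planar graphs.

**Dynamic Minimum Cut in General Graphs.** Thorup [Tho07] obtained $\tilde O(\sqrt n)$ update time for cuts of polylogarithmic size. Subpolynomial time is known for exact cuts of bounded integer size [JST24], currently up to about $2^{\log^{3/4}n}$ [EHL26], and for approximate cuts [EHL25]. Exact sublinear algorithms exist for unweighted graphs [GHN+23]. These results give subpolynomial time for simple unweighted planar graphs, whose minimum cut is at most five, but not for general weights.

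**Vertex Sparsifiers.** Stacking vertex sparsifiers and rebuilding them periodically is an established technique [CGH+20, JS21, FGPP24], and Appendix A follows it. Linear-size sparsifiers were known for cuts of bounded integer size [CDK+21]. Ours is exact for real weights, with the threshold set by the girth. Packing trees so that a short cut uses at most two edges of one of them is due to Karger [Kar00]. We use such a packing only in the analysis.

## 4 Preliminaries

Graphs are undirected and may have parallel edges. Two parallel edges form a cycle, and a forest has girth $\infty$. For a set of edges or a subgraph $F$, we write $w(F)$ for its total weight. Generic weights make shortest paths unique. *Suppressing* a vertex of degree two replaces its two edges by one edge whose weight is their sum.

An edge set is *even* if it meets every vertex an even number of times. A nonempty even set contains a cycle. In a connected plane graph, the even sets correspond to the cuts of the dual graph, and the spanning trees correspond to the complements of the spanning trees of the dual.

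We use two published results.

**Theorem 4.1 ([Fre87]).** *An $r$-division of a subcubic planar graph with $N$ edges can be computed in $O(N\log N)$ time.*

**Theorem 4.2 (Fractional tree packing [NW61, Tut61]).** *Suppose every cut of a connected weighted graph has weight at least $g>0$. Then there is a probability distribution on its spanning trees in which each edge $e$ appears with probability at most $2w(e)/g$.*

Given a spanning tree $T$, we call the edges outside $T$ *chords*. Applying Theorem 4.2 to the dual graph gives the following.

**Corollary 4.3.** *Suppose every cycle of a connected plane graph has weight at least $g$, where $0<g<\infty$. Then there is a random spanning tree for which each edge $e$ is a chord with probability at most $2w(e)/g$.*

## 5 Online Maintenance of Short DDG Entries

This section proves Theorem 2.2. Throughout, $P$ is subcubic and planar, and its weights are generic.

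### 5.1 The Data Structure

**Definition 5.1 (Skeleton).** A path is *relevant* if it is the shortest path between two distinct terminals and has weight at most $g(P)$. Let $H(P,K)$ be the union of the relevant paths. The *nodes* are the terminals and the vertices of degree three in $H(P,K)$. They cut $H(P,K)$ into paths, called *links*. The *skeleton* $\mathrm{Sk}(P,K)$ has one edge for each link, with the same ends and the same weight.

The inner vertices of a link have degree two in $H(P,K)$ and are not terminals. Hence a relevant path that uses one edge of a link uses the whole link. It follows that every link has two distinct ends and that every relevant path is a concatenation of links. This gives properties 1 and 2.

**Initialization and Updates.** Initially, and after every operation, we compute the skeleton from scratch. We find a shortest cycle by computing, for each edge, a shortest path between its ends that avoids it. We find the relevant paths by running Dijkstra's algorithm from every terminal. We then compare the old and new lists of links and report the difference. This takes $r^{O(1)}$ time.

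**Counting the Changes.** Property 3 rests on two lemmas. The first is proved in Section 5.2.

**Lemma 5.2.** *The skeleton has $O(|K|)$ nodes and links.*

Let $P^t$, $K^t$ and $H^t$ denote the graph, the terminal set and the union of the relevant paths after $t$ operations.

**Lemma 5.3.** *For $t\le t'$, every edge of $H^t$ that is still present in $P^{t'}$ belongs to $H^{t'}$.*

*Proof.* Let $Q$ be relevant at time $t$, and remove from it the edges deleted up to time $t'$. Let $Q'$ be one of the remaining subpaths with at least one edge. Each end of $Q'$ is an end of $Q$ or of a deleted edge, so it lies in $K^{t'}$. The path $Q'$ is shortest in $P^t$, and therefore also in the subgraph $P^{t'}$. Finally,
$$w(Q')\le w(Q)\le g(P^t)\le g(P^{t'}).$$
So $Q'$ is relevant at time $t'$. ∎

*Proof of property 3.* Consider a vertex of degree three in $H^t$. By Lemma 5.3, it either keeps its three edges in $H^{t+1}$ or is an end of the deleted edge, which makes it a terminal. Hence a node remains a node forever. By Lemma 5.2 applied to the final graph, only $O(k)$ nodes ever appear.

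Again by Lemma 5.3, a link survives an operation unless it contains the deleted edge or one of its inner vertices becomes a node. Each deleted edge and each new node destroys at most one link. At most $3k$ edges are deleted, because their ends are terminals. So $O(k)$ links are destroyed in total. Every link ever created is either destroyed or belongs to the final skeleton, so $O(k)$ links are created. ∎

### 5.2 The Size of the Skeleton

**Overview.** We show that the relevant paths have total weight $O(|K|\cdot g(P))$. A planar graph of this weight and girth has only $O(|K|)$ independent cycles. The weight bound comes from the next lemma, whose proof we give afterwards.

**Lemma 5.4.** *Let $P$ be connected, let $T$ be any spanning tree, and let $|K|=k\ge2$. Let $\mathcal Q$ be a family of shortest paths with ends in $K$, each containing at most two chords. Then the edges of the paths in $\mathcal Q$ can be covered by $O(k)$ paths, each of which is a subpath of a member of $\mathcal Q$.*

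*Proof of Lemma 5.2.* Put $g=g(P)$, $k=|K|$ and $H=H(P,K)$. Every vertex of degree one in $H$ is a terminal. If $g=\infty$, then $H$ is a forest with at most $k$ leaves, and the claim follows.

Let $g<\infty$. We treat each connected component with at least two terminals separately, keeping the same value of $g$. So assume that $P$ is connected, and draw $T$ from Corollary 4.3.

A relevant path has weight at most $g$, so its expected number of chords is at most $2$. By Markov's inequality, it has at most two chords with probability at least $1/3$.

Let $H_T$ be the union of the relevant paths with at most two chords. Each edge of $H$ lies in $H_T$ with probability at least $1/3$. By Lemma 5.4, $H_T$ is always covered by $O(k)$ paths of weight at most $g$. Therefore
$$w(H)\le 3\,\mathbb E[w(H_T)]=O(kg).$$

Since $H\cap T$ is a forest, $|E(H)|-|V(H)|\le|E(H)\setminus T|$. Taking expectations,
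$$|E(H)|-|V(H)|\le 2w(H)/g=O(k).$$

Let $n_i$ be the number of vertices of degree $i$ in $H$. Counting degrees gives $n_3-n_1=2(|E(H)|-|V(H)|)$, and $n_1\le k$. So there are $O(k)$ nodes. Each node is an end of at most three links. ∎

**Partitioning the Tree.** It remains to prove Lemma 5.4. Fix $T$ and a planar embedding of $P$.

For a nonempty vertex set $X$, the *cells* of $X$ are the components of $T-X$. The *parts* of $X$ are its cells together with the singletons $\{x\}$ for $x\in X$. The parts partition the vertex set, and there are at most $4|X|$ of them. The *ports* of a cell are its neighbors in $T$ that belong to $X$. We call $X$ *closed* if every cell has at most two ports.

Every nonempty set $Y$ is contained in a closed set of size at most $2|Y|$. To obtain it, add the vertices of degree three in the minimal subtree of $T$ containing $Y$. There are fewer than $|Y|$ of them, and a cell with three ports would contain one.

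**Lemma 5.5.** *For every closed set $X$ there is a closed set $X'\supseteq X$ with $|X'|=O(|X|)$ and the following property. For every cell $B'$ of $X'$, the chords with an end in $B'$ have their other ends in at most three parts of $X$.*

*Proof.* The plane tree $T$ has a single face. Walking once around it passes every chord end once and so arranges the chord ends on a circle. The chords are disjoint curves inside this face, so no two of them cross with respect to the circular order.

A *side* of a part is a maximal stretch of the walk that stays in that part. A part has one side for each tree edge leaving it. So a cell has at most two sides, a singleton has at most three, and there are $O(|X|)$ sides in total.

For distinct sides $I$ and $J$, the chords joining them form a *bundle*. The sides and the nonempty bundles form a simple outerplanar graph. Hence there are $O(|X|)$ nonempty bundles.

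We claim that, among the chords joining $I$ to other sides, those of one bundle have consecutive ends in $I$. Otherwise there are ends $a,b,c$ in this order in $I$ such that the chords at $a$ and $c$ lead to $J$, while the chord at $b$ leads to a third side. The chord at $b$ separates $a$ from $c$ on the circle, and all of $J$ lies in one of the two resulting arcs. It therefore crosses the chord at $a$ or the chord at $c$, a contradiction.

For each nonempty bundle and each of its two sides, mark the first and the last end of the bundle in that side. Let $Y$ consist of $X$ and the vertices at the marked ends. Let $X'\supseteq Y$ be closed with $|X'|\le2|Y|=O(|X|)$.

A cell $B'$ of $X'$ is contained in a cell $B$ of $X$. Each of its at most two sides $I'$ is an interval of a side $I$ of $B$ and contains no marked end. If $I'$ contained ends of two different bundles, it would contain the last end of the earlier one, which is marked. So $I'$ meets at most one bundle. Every chord end in $I'$ that belongs to no bundle has its other end in $I$, and hence in $B$.

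The chords at $B'$ thus lead to $B$ and to at most two further parts. ∎

*Proof of Lemma 5.4.* Let $X_0\supseteq K$ be closed with $|X_0|\le2k$. Obtain $X_1$ from $X_0$, and $X_2$ from $X_1$, by Lemma 5.5. Then $K\subseteq X_0\subseteq X_1\subseteq X_2$ and $|X_2|=O(k)$.

For $j\in\{0,1,2\}$ and each part $B$ of $X_j$, define a set of *exits* $\mathrm{Ex}_j(B)\subseteq X_j$.

- If $B=\{x\}$ with $x\in X_j$, its only exit is $x$.
- If $B$ is a cell and $j=0$, its exits are its ports.
- If $B$ is a cell and $j\ge1$, its exits are its ports together with the sets $\mathrm{Ex}_{j-1}(A)$, for the at most three parts $A$ of $X_{j-1}$ to which chords from $B$ lead.

For $j=0,1,2$ these sets have size at most $2$, $8$ and $26$, respectively.

We claim that every path that starts in a part $B$ of $X_j$, ends in $K$ and has at most $j$ chords contains a vertex of $\mathrm{Ex}_j(B)$. This is clear if $B=\{x\}$ with $x\in X_j$. If $B$ is a cell, it contains no terminal, so the path has a first edge that is not a tree edge inside $B$. If that edge belongs to $T$, it leads to a port. Otherwise it is a chord, so $j\ge1$ and it leads to one of the parts $A$ above. The rest of the path has at most $j-1$ chords, and the claim follows by induction.

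Now let $e$ be an edge of some $Q\in\mathcal Q$. There are only $O(k)$ edges with both ends in $X_2$, and we cover each such $e$ by itself.

Otherwise $e$ has an end $z$ in a cell $B$ of $X_2$. Apply the claim to the two subpaths of $Q$ that lead from $z$ to the ends of $Q$. We obtain exits $u,v\in\mathrm{Ex}_2(B)$, one on each subpath, and both differ from $z$ because $z\notin X_2$. The subpath of $Q$ between $u$ and $v$ therefore contains $e$.

This subpath is the unique shortest path between $u$ and $v$. Hence each cell gives rise to at most $\binom{26}{2}$ such subpaths, and there are $O(k)$ cells. ∎

This completes the proof of Theorem 2.2.

## A Reduction from Dynamic Girth to Skeletons

**Theorem A.1.** *Let $G$ have nonnegative weights and initially at most $n$ edges. Suppose it undergoes at most $n$ online edge insertions and deletions and is subcubic and planar at all times. Then $g(G)$ can be maintained deterministically in total time $n\cdot2^{O(\sqrt{\log n})}$.*

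Vertices are created and removed together with their edges. We fix an integer $\rho$ later and put $r=\rho^2$. We define a recursive structure $\mathcal A(N)$ for at most $N$ initial edges and at most $N$ updates. If $N\le r$, it recomputes a shortest cycle after each update. Assume from now on that $N>r$.

**Phases.** We split the updates into at most $\rho$ phases of at most $\lceil N/\rho\rceil$ updates each. At the start of a phase we compute an $r$-division of the current graph, which has at most $2N$ edges.

Edges inserted during the phase are *new* and belong to no piece. A vertex is a *terminal* if it is a boundary vertex or an end of an edge that has been inserted or deleted during the phase. Pieces thus only lose edges and gain terminals.

**Breaking Ties.** Number the edges of each piece from $1$. Give the $j$-th edge the weight $w'(e)=w(e)+\epsilon2^j$, and give a new edge the weight $w'(e)=w(e)+\epsilon$. Choose $\epsilon>0$ so small that, throughout the phase, the order of edge sets by $w'$ refines their order by $w$.

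Then $w'$ is generic on every piece. The algorithm compares $w'$-weights only inside a piece. It does so by comparing pairs of a real number and an $O(r)$-bit integer lexicographically, so it never needs the value of $\epsilon$.

**The Next Level.** We run Theorem 2.2 on every piece with the weights $w'$. A heap stores the $w$-weight of the shortest cycle of each piece.

Let $S$ consist of the skeletons of all pieces and the new edges currently present, all with their $w$-weights. A suppressed vertex is not a terminal, so all of its edges lie in one piece. Hence $S$ arises from a subgraph of $G$ by suppressing vertices of degree two. No link is a loop, so $S$ is subcubic and planar.

Every vertex lies in at most three pieces. The terminal sets of the pieces therefore have total size $O(N/\rho)$ at the end of the phase. By property 3 of Theorem 2.2, the number of initial edges of $S$ plus the number of its updates during the phase is at most $CN/\rho$, for an absolute constant $C\ge2$.

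At the start of each phase we create a fresh copy of $\mathcal A(\lfloor CN/\rho\rfloor)$ on $S$. After each update to $G$, we pass the changes of $S$ to this copy, deletions first. Every intermediate graph is then a subgraph of the old or the new $S$, so it is subcubic and planar.

**Queries.** The structure returns the smaller of the heap minimum and the answer of the next level. The following lemma shows that this is correct.

**Lemma A.2.** *At all times, $g(G)=\min\{g(S),\ \min_P g(P)\}$, where $P$ ranges over the current pieces.*

*Proof.* Every cycle of $S$ or of a piece yields a cycle of $G$ with the same weight. For the converse, let $Z$ be a cycle of $G$ with minimum $w'$-weight. It also has minimum $w$-weight. If it lies in one piece, we are done.

Otherwise, cut $Z$ at its terminals. Each resulting path is a new edge, or a path $Q$ between two distinct terminals inside one piece $P$. We show that every such $Q$ is relevant in $P$.

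First, $w'(Q)\le w'(Z)$, and $w'(Z)$ is at most the $w'$-girth of $P$. Second, suppose that $P$ has a path $Q'$ with the same ends and $w'(Q')<w'(Q)$. The symmetric difference of $Z\setminus Q$ and $Q'$ is even. It is nonempty, because $Z$ has an edge outside $P$. Its $w'$-weight is less than $w'(Z)$, so it contains a cycle lighter than $Z$. This is a contradiction.

Thus $Z$ is a concatenation of links and new edges, and it appears in $S$. ∎

**Analysis.** Let $F(N)$ be the total running time of $\mathcal A(N)$. An update affects at most six pieces. Apart from the recursive structure, a phase therefore costs $N r^{O(1)}\log n$ time, including its initialization. Hence
$$F(N)\le\rho\left(N r^{O(1)}\log n+F(\lfloor CN/\rho\rfloor)\right)\qquad\text{for }N>r,$$
and $F(N)\le Nr^{O(1)}$ for $N\le r$.

Take $\rho=\lceil C\rceil\cdot2^{\lceil\sqrt{\log n}\rceil}$. The recursion then has depth $D=O(\sqrt{\log n})$. Each level increases the bound on $F(N)/N$ by a factor of at most $C$, plus an additive $r^{O(1)}\log n$. We obtain
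$$F(n)\le n\cdot C^{D}\,r^{O(1)}\log n=n\cdot2^{O(\sqrt{\log n})}.$$
This proves Theorem A.1. ∎

## B Dynamic Minimum Cut

We now prove Theorem 2.1. The embedding of $G$ is given by the cyclic order of the edge ends around each vertex.

**Reducing Degrees.** Define a graph $\widehat G$ with one vertex for each edge end of $G$. Join the two ends of each edge by a *real* edge of the same weight. Join the ends at each vertex of $G$ into a path of zero-weight edges that follows their cyclic order from an arbitrary starting point. The graph $\widehat G$ is subcubic and planar.

Each cycle of $G$ lifts to a cycle of $\widehat G$ with the same weight. Conversely, the zero-weight paths form a forest, so the real edges of any cycle of $\widehat G$ form a nonempty even set in $G$. Hence $g(\widehat G)=g(G)$.

An update to $G$ causes $O(1)$ deletions and insertions in $\widehat G$, and we perform the deletions first. A change of weight counts as a deletion followed by an insertion. We apply Theorem A.1 to $\widehat G$ and restart it after every $\Theta(n)$ updates. This maintains the girth within the claimed time.

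**Passing to the Dual.** Let $G^*$ be the disjoint union of the duals of the components of $G$. Its vertices are the face walks of $G$, and each face walk gives the cyclic order at its dual vertex.

Inserting or deleting an edge of $G$ adds or removes two edge ends, and it either splits one face walk or merges two. We store the path representing each face walk in a balanced search tree that supports splitting and concatenation. We can then find the ends of these paths and update $\widehat{G^*}$ by $O(1)$ edge deletions and insertions in $O(\log n)$ time. So $g(G^*)$ is maintained within the same bound.

Let $f$ be the number of face walks, where an isolated vertex counts as one. By Euler's formula, $G$ has $(|V|-|E|+f)/2$ components. If there is more than one, the minimum cut is empty and has weight zero. Otherwise its weight is $g(G^*)$, and the real edges of a shortest cycle of $\widehat{G^*}$ form a minimum cut of $G$. We store the answers after each update, so a query takes $O(1)$ time.

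**Listing the Cut.** Flag an edge at any level of the recursion if the path it represents contains a real edge. With each link and each stored cycle, keep the list of its flagged edges. These lists are computed together with the skeletons at no extra asymptotic cost.

To list the cut, locate the stored cycle that attains the minimum and expand its flagged edges level by level. Every edge visited leads to a real edge within $D$ steps, so this takes $O(\sqrt{\log n})$ time per edge of the cut. This completes the proof of Theorem 2.1. ∎
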